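\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\sph{\mathbb S^{n-1}}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\va{\varepsilon}
\def\og{\omega}
\def\one{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[Discrepancy in high dimensions]{Spherical cap discrepancy in high dimensions and Euclidean sections of $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal spherical cap discrepancy of $N\ge n$ points on $\sph$ has the order $\sqrt{n/N}$, which is that of random points, precisely when $N$ is polynomially bounded in $n$. We also prove that an embedding of $\ell_2^n$ into $\ell_1^N$ with distortion $1+\va$ requires $N\ge cn\va^{-2}$ whenever $1/\va$ is polynomially bounded in $n$. Thus Gordon's estimate in Dvoretzky's theorem for $\ell_1^N$ is sharp. The lower bounds come from a matrix-valued Stolarsky principle and the positivity of certain Taylor coefficients.
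\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the uniformity of finite subsets of the unit sphere $\sph\subset\RR^n$, $n\ge2$, when the dimension is large, and with related questions about embeddings of the sphere.

Let $\sigma$ be the normalized surface measure, and let $K(x,t)=\{z\in\sph: x\cdot z\ge t\}$ denote a spherical cap. For $Z=\{z_1,\dots,z_N\}\subset\sph$ put
$$
D(Z)=\sup_{x\in\sph,\ t\in\RR}\Big|\frac{\#\{j: z_j\in K(x,t)\}}N-\sigma\big(K(x,t)\big)\Big|,
\qquad \mathcal D(N,n)=\inf_{Z}D(Z).
$$
For fixed $n$, Beck \cite{Beck} determined $\mathcal D(N,n)$ up to a factor $\sqrt{\log N}$, with constants depending on $n$. When $n$ grows, the benchmark is random sampling. For any probability measure $\sigma'$ on $\sph$, independent samples $z_j$ from $\sigma'$ satisfy
\begin{equation}\label{vc}
\EE\sup_{K}\Big|\frac{\#\{j:z_j\in K\}}N-\sigma'(K)\Big|\le C\sqrt{\frac nN},
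\end{equation}
where $K$ runs over all caps and $C$ is absolute, see \cite{Tal}. Can a carefully designed set do better?

Two kinds of lower bounds are available. Any $n$ points lie on a hyperplane, so $\mathcal D(N,n)\ge n/(2N)$ for $N\ge n$. There are also bounds for the $L^2$ discrepancy with explicit dependence on the dimension \cite{BB,BDP}. These never exceed $N^{-1/2}$, which bounds the $L^2$ discrepancy of random points. For $N=n^2$, say, both fall short of \eqref{vc} by a factor $\sqrt n$. Our first theorem closes this gap.

\begin{thm}\label{caps}
Let $m\ge 2$ be an integer.
\begin{enumerate}[\rm (i)]
\item There is $c_m>0$ such that for $n\le N\le n^m$
$$c_m\sqrt{n/N}\le \mathcal D(N,n)\le C\sqrt{n/N}.$$
\item For $N\ge n^m$ one has $\mathcal D(N,n)\le C m^{-1/4}\sqrt{\log m}\,\sqrt{n/N}$.
\end{enumerate}
Here $C$ is an absolute constant.
\end{thm}

In other words, for $N\ge n$ the rate \eqref{vc} is optimal up to a constant factor if and only if $\log N/\log n$ stays bounded.

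The same question has a long history in the geometry of Banach spaces. Figiel, Lindenstrauss, and Milman \cite{FLM} showed that for $1\le p<2$ the space $\ell_p^N$ has almost Euclidean subspaces of proportional dimension. Gordon \cite{Gor} proved that $\ell_2^n$ embeds into it with distortion $1+\va$ as soon as $N\ge Cn\va^{-2}$. For $p=1$, this is the number of segments whose Minkowski sum approximates the Euclidean ball to within $\va$.

Gordon's estimate is sharp for \emph{random} embeddings, see \cite{PVZ}. For arbitrary embeddings into $\ell_1^N$, Bourgain, Lindenstrauss, and Milman \cite{BLM} obtained $N\ge c(n)\va^{-2(n-1)/(n+2)}$, a bound designed for fixed $n$. Li, Wang, and Woodruff \cite{LWW} showed that some $n$-dimensional subspaces of $L_p$ require $\va^{-2}$ coordinates, up to logarithms. (We also recall, but have not been able to consult, a recent preprint of Y.~Li which raises this to $n\va^{-2}$, again for worst-case subspaces and up to logarithms.) We prove the sharp bound for Euclidean space itself.

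\begin{thm}\label{sections}
Let $m\in\mathbb N$, and assume that $p\in[1,\infty)$ is not an even integer. If $n^{-m}\le\va\le1$ and a linear map $T:\RR^n\to\RR^N$ satisfies
$$|x|\le\|Tx\|_p\le(1+\va)|x|\quad\text{for all }x\in\RR^n,$$
then $N\ge c_{p,m}\,n\va^{-2}$.
\end{thm}

Consequently, for fixed $1\le p<2$ and $\delta>0$, and for $N^{-1/2+\delta}\le\va\le1$, the largest dimension of a $(1+\va)$-Euclidean subspace of $\ell_p^N$ has the order $\va^2N$.

A third form of the question involves the geodesic distance $\rho(x,y)=\arccos(x\cdot y)$. Put $\sgn 0=1$. The hyperplanes $z_1^\perp,\dots,z_N^\perp$ form an \emph{$\va$-uniform tessellation} \cite{PV,BL} if
\begin{equation}\label{tess}
\Big|\frac{\#\{j:\sgn(x\cdot z_j)\ne\sgn(y\cdot z_j)\}}N-\frac{\rho(x,y)}\pi\Big|\le\va\quad\text{for all }x,y\in\sph.
\end{equation}
The analog of \eqref{vc} for wedges shows that $Cn\va^{-2}$ random hyperplanes suffice. This, too, is optimal.

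\begin{thm}\label{tessel}
If $n^{-m}\le\va\le\frac12$, then \eqref{tess} implies $N\ge c_m\,n\va^{-2}$.
\end{thm}

Our starting point is the method of Bilyk and Dai \cite{BD}. They extend Stolarsky's identity \cite{Stol} between $L^2$ discrepancy and energy to general positive definite kernels, and they read off positive definiteness from the signs of Taylor coefficients. Bilyk and Brauchart \cite{BB} later observed that the diagonal terms of the high Taylor powers already give Beck's lower bound.

To gain the missing factor $\sqrt n$, we apply this method to a \emph{matrix}, essentially the Hessian of a smoothed discrepancy function. Its Hilbert--Schmidt norm is at least of order $N^{-1/2}$ in mean square. The new step is to show that, after a small fraction of the points is discarded, this norm is at most of order $D(Z)/\sqrt n$. Two devices in that step come from elsewhere. Gaussian perturbations adapted to a Hessian are familiar from spin glass optimization, see e.g.\ \cite{Sub}, and the removal of outliers by a minimax argument is used in robust statistics \cite{SCV}.

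In \S\ref{prelim} we set up the matrix Stolarsky principle. In \S\ref{s.ridge} we deduce a general lower bound for ridge functions, Theorem \ref{ridge}, and in \S\ref{s.appl} we obtain from it the three lower bounds stated above.

Part (ii) of Theorem \ref{caps} is proved in \S\ref{s.upper}. We do not determine the order of $\mathcal D(N,n)$ for superpolynomial $N$; in particular, Beck's logarithmic gap in fixed dimension remains. In \S\ref{s.box} we record a simpler argument for boxes in the cube. The upper bound for the matrix is stated as Lemma \ref{key}, and its proof occupies \S\ref{s.tech}.

\section{Preliminaries}\label{prelim}

Throughout, $g$ is a standard Gaussian vector in $\RR^n$, $\gamma$ is a standard Gaussian variable, and $\|A\|$ is the Hilbert--Schmidt norm of a symmetric matrix $A$. For a finite signed measure $\nu$ on $\sph$ we write
$$I_F(\nu)=\iint F(z\cdot z')\,d\nu(z)\,d\nu(z').$$

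We need two moment estimates. For $k\in\mathbb N$, $x\in\sph$, and a symmetric matrix $B$ with $\tr B=0$,
\begin{equation}\label{mom}
\int (x\cdot z)^{2k}\,d\sigma(z)\le C_kn^{-k},\qquad \int (z^TBz)^{2k}\,d\sigma(z)\le C_k\|B\|^{2k}n^{-2k}.
\end{equation}
Indeed, a nonnegative homogeneous polynomial $P$ of degree $2l$ satisfies
$$\EE P(g)=\EE|g|^{2l}\int P\,d\sigma\ge n^l\int P\,d\sigma.$$
This gives the first estimate. For the second, note that $\EE(g^TBg)^2=2\|B\|^2$. By Gaussian hypercontractivity, the $L^{2k}$ norm of a quadratic polynomial in $g$ is at most $2k-1$ times its $L^2$ norm.

Let $\Psi$ be the class of functions
\begin{equation}\label{psi}
f(t)=\int_0^\infty\cos(\og t)\,d\tau(\og),\qquad t\in\RR,
\end{equation}
where $\tau$ is a nonzero finite positive measure on $(0,\infty)$. Given $\xi\in\Psi$ and a finite positive measure $\mu$ on $\sph$, define the \emph{matrix discrepancy}
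\begin{equation}\label{H}
H_{\xi,\mu}(x)=\int_{\sph}\xi(x\cdot z)\Big(zz^T-\frac1nI\Big)\,d(\mu-\sigma)(z),\qquad x\in\RR^n.
\end{equation}

\begin{prop}\label{stol}
Let $\xi\in\Psi$ and $F_k(t)=t^{2k}(t^2-\frac1n)$, $k\ge0$.
\begin{enumerate}[\rm (i)]
\item (Stolarsky principle) There are numbers $\kappa_k>0$, depending only on $\xi$ and $k$, such that
$$\EE\|H_{\xi,\mu}(g)\|^2=\sum_{k=0}^\infty\kappa_k\,I_{F_k}(\mu-\sigma).$$
Every term of this series is nonnegative.
\item If $\mu$ has total mass $\theta\le1$ and is supported on at most $N$ points, then
$$I_{F_k}(\mu-\sigma)\ge\frac{\theta^2}{2N}-C_kn^{-k-1}.$$
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\tau$ be the measure representing $\xi$. For $z,z'\in\sph$ and $t=z\cdot z'$ we have
$$\EE\cos(\og\, g\cdot z)\cos(\og' g\cdot z')=e^{-(\og^2+\og'^2)/2}\cosh(\og\og't).$$
Expanding $\cosh$ and integrating, we find that
$$\EE\,\xi(g\cdot z)\xi(g\cdot z')=\sum_{k=0}^\infty\kappa_kt^{2k},\qquad
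\kappa_k=\frac1{(2k)!}\Big(\int_0^\infty\og^{2k}e^{-\og^2/2}\,d\tau(\og)\Big)^2>0.$$
The series converges uniformly on $[-1,1]$, because $\sum\kappa_k=\EE\,\xi(\gamma)^2<\infty$. The inner product of $zz^T-\frac1nI$ and $z'z'^T-\frac1nI$ equals $t^2-\frac1n$, and the identity follows. Each energy $I_{F_k}(\nu)$ is nonnegative, being the squared norm of the tensor $\int z^{\otimes2k}\otimes(zz^T-\frac1nI)\,d\nu(z)$.

(ii) We have $F_k(1)\ge\frac12$ and $F_k\ge-n^{-k-1}$ on $[-1,1]$. If $w_j$ are the masses of the atoms of $\mu$, then
$$I_{F_k}(\mu)\ge\frac12\sum_jw_j^2-n^{-k-1}\ge\frac{\theta^2}{2N}-n^{-k-1}.$$
By rotation invariance, $I_{F_k}(\mu-\sigma)=I_{F_k}(\mu)+(1-2\theta)I_{F_k}(\sigma)$. Finally, $0\le I_{F_k}(\sigma)\le C_kn^{-k-1}$ by \eqref{mom}.
\end{proof}

\section{Discrepancy of ridge functions}\label{s.ridge}

Fix $f\in\Psi$, $b\ge0$, and $m\in\mathbb N$, and set $W(x)=(1+|x|^2/n)^b$. In this section and in \S\ref{s.tech}, constants depend only on $f$, $b$, and $m$.

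If $\Sigma$ is positive semidefinite and $\tr\Sigma\le Ln$, then
\begin{equation}\label{W}
\EE\,W(x+\Sigma^{1/2}g)\le C_{L}W(x),\qquad \EE\,W(g)^2\le C.
\end{equation}
This holds because $W(x+y)\le2^bW(x)W(y)$ and, by Minkowski's inequality, the $L^q$ norm of $|\Sigma^{1/2}g|^2$ is at most $C_q\tr\Sigma$ for every $q\ge1$.

\begin{thm}\label{ridge}
Let $\mu$ be a probability measure on $\sph$ supported on at most $N$ points. Suppose that $\va\ge n^{-m}$ and
\begin{equation}\label{hyp}
\Big|\int_{\sph}f(x\cdot z)\,d(\mu-\sigma)(z)\Big|\le\va\,W(x)\quad\text{for all }x\in\RR^n.
\end{equation}
Then $\va\ge c\min\{1,\sqrt{n/N}\}$.
\end{thm}

The gain of $\sqrt n$ is contained in the next lemma.

\begin{lem}\label{key}
There is $\xi\in\Psi$, depending only on $f$ and $m$, with the following property. Under the hypotheses of Theorem \ref{ridge}, there is a measure $0\le\mu'\le\mu$ of mass at least $1-C\va$ such that
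$$\|H_{\xi,\mu'}(x)\|\le\frac{C\va}{\sqrt n}\,W(x)\quad\text{for all }x\in\RR^n.$$
\end{lem}

The lemma is proved in \S\ref{s.tech}. Let us first see how it implies the theorem.

\begin{proof}[Proof of Theorem \ref{ridge}]
If the mass of $\mu'$ is less than $\frac12$, then $\va\ge c$ and we are done. Otherwise we keep only the term $k=2m$ in Proposition \ref{stol}. Together with Lemma \ref{key} and \eqref{W}, this gives$$\kappa_{2m}\Big(\frac1{8N}-Cn^{-2m-1}\Big)\le\EE\|H_{\xi,\mu'}(g)\|^2\le\frac{C\va^2}n.$$
Since $n^{-2m}\le\va^2$, it follows that $1/N\le C\va^2/n$.
\end{proof}

\section{Caps, Euclidean sections, and tessellations}\label{s.appl}

In each case we only have to produce a function $f\in\Psi$ for which \eqref{hyp} holds. We write $\nu=\mu-\sigma$.

\subsection{Proof of part (i) of Theorem \ref{caps}}
The upper bound is \eqref{vc}. For the lower bound, let $\mu=\frac1N\sum\delta_{z_j}$ and $f(t)=e^{-t^2/2}$, which belongs to $\Psi$. For every $x\in\RR^n$,
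$$\Big|\int f(x\cdot z)\,d\nu(z)\Big|=\Big|\int_\RR f'(t)\,\nu\{z:x\cdot z\ge t\}\,dt\Big|\le2D(Z).$$
The one-point cap $K(z_1,1)$ shows that $D(Z)\ge1/N\ge n^{-m}$. Now apply Theorem \ref{ridge} with $\va=2D(Z)$ and $b=0$. \qed

\begin{rem}
The same proof works for points with arbitrary nonnegative weights of total mass one.
\end{rem}

\subsection{Proof of Theorem \ref{sections}}
Clearly $N\ge n$. Let $a_j$ be the nonzero rows of $T$, and put
$$S=\sum_j|a_j|^p,\qquad\mu=\frac1S\sum_j|a_j|^p\,\delta_{a_j/|a_j|},\qquad\beta=\int|e_1\cdot z|^p\,d\sigma(z).$$
Integrating $\|Tx\|_p^p$ over the sphere gives $1\le S\beta\le(1+\va)^p$. Hence $\int|x\cdot z|^p\,d\mu=\|Tx\|_p^p/S$ lies within a factor $(1+\va)^p$ of $\beta|x|^p$. By \eqref{mom} and H\"older's inequality, $\beta\le C_pn^{-p/2}$. Therefore
\begin{equation}\label{lp}
\Big|\int|x\cdot z|^p\,d\nu(z)\Big|\le C_p\,\va\,\big(|x|^2/n\big)^{p/2},\qquad x\in\RR^n.
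\end{equation}

Since $p$ is not even, there is an integer $l\ge1$ with $2l-2<p<2l$. Let $P$ be the Taylor polynomial of the cosine of degree $2l-2$. The function $\cos-P$ does not change sign on $\RR$, so by scaling
\begin{equation}\label{rep}
\int_0^\infty\big(\cos(\og t)-P(\og t)\big)\,\og^{-p-1}\,d\og=\alpha_p|t|^p,\qquad\alpha_p\ne0.
\end{equation}

Consider the operator
$$Qh(t)=\sum_{i=0}^l(-1)^i\binom li\,\EE\,h(t+\sqrt i\,\gamma).$$
It multiplies $\cos(\og t)$ by $(1-e^{-\og^2/2})^l$. It annihilates $P(\og t)$, because $\EE P(\og(t+\sqrt s\,\gamma))$ is a polynomial in $s$ of degree less than $l$. Applying $Q$ to \eqref{rep}, with Fubini's theorem justified by the constant sign, we obtain
$$f(t):=\alpha_p\,Q\big(|\cdot|^p\big)(t)=\int_0^\infty\cos(\og t)\,(1-e^{-\og^2/2})^l\,\og^{-p-1}\,d\og.$$
Thus $f\in\Psi$.

For $z\in\sph$, the variable $g\cdot z$ is standard Gaussian. Averaging \eqref{lp} over the points $x+\sqrt i\,g$ and using \eqref{W}, we get \eqref{hyp} with $b=p/2$ and with $C_p\va$ in place of $\va$, where we may take $C_p\ge1$. Theorem \ref{ridge} then gives $\va\ge c_{p,m}\sqrt{n/N}$. \qed

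\begin{rem}
Even integers must be excluded. For such $p$, Carath\'eodory's theorem provides an isometric embedding of $\ell_2^n$ into $\ell_p^N$ with $N\le n^p$.
\end{rem}

\subsection{Proof of Theorem \ref{tessel}}
If $N<n$, some $x\in\sph$ is orthogonal to all $z_j$, and the pair $x,-x$ violates \eqref{tess}. So $N\ge n$.

Let $\mu=\frac1N\sum\delta_{z_j}$. A random hyperplane separates $x$ and $y$ with probability $\rho(x,y)/\pi$, so \eqref{tess} says that
$$\Big|\int\sgn(x\cdot z)\sgn(y\cdot z)\,d\nu(z)\Big|\le2\va\quad\text{for all }x,y\ne0.$$
Apply this to the pair $x+g$, $x+g'$, where $g'$ is an independent copy of $g$, and take expectations. We have $\EE\sgn(t+\gamma)=\erf(t/\sqrt2)$, and $\nu$ has total mass zero. Hence \eqref{hyp} holds with $b=0$, with $2\va$ in place of $\va$, and with
$$f(t)=1-\erf^2\Big(\frac t{\sqrt2}\Big)=\frac4\pi\int_0^1\frac{e^{-t^2(1+s^2)/2}}{1+s^2}\,ds.$$
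The last identity holds at $t=0$ and is checked by differentiation. It exhibits $f$ as a mixture of Gaussians, so $f\in\Psi$ and Theorem \ref{ridge} applies. \qed

\section{Superpolynomially many points}\label{s.upper}

We now prove part (ii) of Theorem \ref{caps}. Most of the points will be random, and the rest will cancel their harmonics of low degree. Constants in this section are absolute, and function norms refer to $\sigma$.

By \eqref{vc} we may assume that $m\ge16$. Put $k=\lfloor m/8\rfloor$, so that $2\le k\le n^k\le N^{1/8}$ and $N\ge2^{16}$. Let $\Pi$ be the orthogonal projection onto spherical polynomials of degree at most $k$. This space has dimension $a\le2n^k$, and by the addition formula its elements satisfy $\|q\|_\infty\le\sqrt a\,\|q\|_2$. For a cap $K$ set $h_K=\one_K-\Pi\one_K$. Then $\|h_K\|_\infty\le2\sqrt a$.

\begin{lem}\label{tail}
For $x,y\in\sph$ one has $\sigma\big(K(x,t)\triangle K(y,t)\big)\le\rho(x,y)/\pi$. Moreover, $\|h_K\|_2\le Ck^{-1/4}$ for every cap $K$.
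\end{lem}

\begin{proof}
Consider the rotations in a plane containing $x$ and $y$. Each of their orbits meets the two caps in arcs which differ by a rotation through the angle $\rho(x,y)$. This proves the first claim.

Let $P_s$ be the heat semigroup on $\sph$, with kernel $p_s$ and eigenvalues $e^{-sl(l+n-2)}$, and take $s=1/(k(n-1))$. The eigenvalues with $l>k$ are at most $e^{-1}$. For $K=K(x,t)$ we have $P_s\one_K=\int p_s(x,y)\one_{K(y,t)}\,d\sigma(y)$, since zonal convolutions commute. Hence
$$(1-e^{-1})\|h_K\|_2^2\le\langle\one_K,\one_K-P_s\one_K\rangle\le\frac1\pi\int p_s(x,y)\rho(x,y)\,d\sigma(y).$$
The right-hand side is at most $Ck^{-1/2}$ by the Cauchy--Schwarz inequality, because $\rho^2\le C(1-x\cdot y)$ and
\[
\int p_s(x,y)(1-x\cdot y)\,d\sigma(y)=1-e^{-1/k}\le 1/k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of part (ii) of Theorem \ref{caps}]
The measure of a cap is $C\sqrt n$-Lipschitz in its angular radius. Discretizing centers and radii at the scale $c/(N\sqrt n)$, we get a family $\mathcal K$ of caps with $\log\#\mathcal K\le Cn\log N$ such that every cap lies between two members of $\mathcal K$ whose measures differ by at most $1/N$. It is therefore enough to treat $K\in\mathcal K$.

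Let $N_2=\lceil N/k\rceil$ and $N_1=N-N_2$. Choose $z_1,\dots,z_{N_1}$ independently according to $\sigma$, and put
$$\Lambda(h)=\sum_{j\le N_1}\Big(h(z_j)-\int h\,d\sigma\Big).$$
By Bernstein's inequality (see \cite[Lemmas 2.2.9 and 2.2.10]{VW}), any $L\ge2$ functions with $\|h\|_2\le\delta$ and $\|h\|_\infty\le4\sqrt a$ satisfy
\begin{equation}\label{bern}
\EE\max_h|\Lambda(h)|\le C\big(\delta\sqrt{N\log L}+\sqrt a\,\log L\big).
\end{equation}

Let $\delta_i=2^{-i}k^{-1/4}$ for $0\le i\le J=\lceil\log_2N\rceil$. Discretize the center and the measure of a cap at the scale $c\delta_i^2$. By Lemma \ref{tail}, this assigns to each $K$ a cap $K_i$ with $\|\one_K-\one_{K_i}\|_2\le\delta_i$, taken from a fixed family of at most $(C/\delta_i)^{4n}$ caps. Write
$$h_K=h_{K_0}+\sum_{i=1}^J(h_{K_i}-h_{K_{i-1}})+(h_K-h_{K_J}).$$
The term with index $i$, $0\le i\le J$, has $L^2$ norm at most $C\delta_i$ and takes at most $(C/\delta_i)^{8n}$ values. The last term has norm at most $1/N$ and takes at most $\#\mathcal K$ values. Summing \eqref{bern}, we obtain
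\begin{equation}\label{chain}
\EE\max_{K\in\mathcal K}|\Lambda(h_K)|\le Ck^{-1/4}\sqrt{nN\log k}+Cn\sqrt a\,\log^2N.
\end{equation}
The second term is absorbed by the first, since $n\sqrt a\le2N^{1/8}$ and $k\le N^{1/8}$.

Let $q$ be the polynomial of degree at most $k$ with $\int qh\,d\sigma=\Lambda(\Pi h)$ for all $h$. It has mean zero, and $\EE\|q\|_2^2\le Na$. By Markov's inequality we may fix the points so that $\|q\|_2\le2\sqrt{Na}$ and the maximum in \eqref{chain} is at most four times its expectation. Then
$$\|q\|_\infty\le2a\sqrt N\le4N^{5/8}\le N_2,$$
so $d\sigma'=(1-q/N_2)\,d\sigma$ is a probability measure. Choose the remaining $N_2$ points by applying \eqref{vc} to $\sigma'$. For $K\in\mathcal K$ this gives
$$\#\{j\le N:z_j\in K\}-N\sigma(K)=\Lambda(\one_K)-\int_Kq\,d\sigma+O\big(\sqrt{nN_2}\big).$$
The right-hand side equals $\Lambda(h_K)+O(\sqrt{nN/k})$, and the result follows from \eqref{chain}.
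\end{proof}

\section{Anchored boxes}\label{s.box}

The star discrepancy $D^*(Z)$ of $N$ points in $[0,1)^n$ is defined like $D(Z)$, using the boxes $\prod[0,t_i)$ and Lebesgue measure. Its optimal value is at most $C\sqrt{n/N}$ \cite{HNWW} and at least $c\min\{1,n/N\}$ \cite{Hin}. (We recall, again without having consulted it, a recent preprint of J.~Dick on the optimality of the exponent of $N$.)

For boxes, a change of covariance gives the sharp order in a restricted range without any Stolarsky identity. The argument adapts bisection bounds for graphs and hypergraphs \cite{Alon,RT}. It is not used elsewhere in the paper, and we do not know whether it has been recorded.

\begin{prop}
There is an absolute $c>0$ such that $D^*(Z)\ge c\sqrt{n/N}$ whenever $n\le N\le cn^{5/3}$.
\end{prop}

\begin{proof}
We may assume that $\va=D^*(Z)\le10^{-4}$. Let $S_j=\{i:z_{j,i}\ge1-\frac1n\}$. For every set $T$ of coordinates,
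\begin{equation}\label{box1}
\Big|\frac{\#\{j:S_j\cap T=\emptyset\}}N-\Big(1-\frac1n\Big)^{|T|}\Big|\le\va.
\end{equation}
Let $T$ omit each coordinate independently with probability $s$. Taking expectations, we get
\begin{equation}\label{box2}
\Big|\frac1N\sum_js^{|S_j|}-\Big(1-\frac{1-s}n\Big)^n\Big|\le\va,\qquad0\le s\le1.
\end{equation}
The subtracted function has second derivative at least $1/e$. The second difference at $s=0,\frac14,\frac12$ therefore gives
$$\frac1N\sum_{|S_j|\ge2}2^{-|S_j|}\ge\frac1{16e}-4\va\ge\frac1{50}.$$

Choose a pair of coordinates in each $S_j$ with $|S_j|\ge2$. At most $n/200$ coordinates lie in more than $\Delta=400N/n$ of these pairs. By \eqref{box1}, at most $N/100$ sets $S_j$ contain such a coordinate, and we discard their pairs. The remaining pairs, indexed by $j\in J$, form a graph of degree at most $\Delta$, and $\frac1N\sum_{j\in J}2^{-|S_j|}\ge\frac1{100}$.

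Put $y_i=b_ig_i+\frac1{2\sqrt\Delta}\sum_{i'\sim i}g_{i'}$, where $b_i\in[\frac12,1]$ makes the variance equal to one. The correlations $r_{ii'}=\EE y_iy_{i'}$ are nonnegative, are at least $1/(2\sqrt\Delta)$ on edges, and have sum at most $n(1+\frac12\sqrt\Delta)^2\le n\Delta$. Also
$$\mathbb P(y_i\ge0,\ y_{i'}\ge0)=\tfrac14\big(1+\tfrac2\pi\arcsin r_{ii'}\big).$$

Take $T=\{i:y_i<0\}$. The events $\{y_i\ge0\}$ are increasing in the independent variables $g_i$, and by Harris's inequality increasing events are positively correlated. Thus $\mathbb P(S_j\cap T=\emptyset)$ is at least $2^{-|S_j|}$ for all $j$, and at least $2^{-|S_j|}(1+\frac1{\pi\sqrt\Delta})$ for $j\in J$. On the other hand, $|T|$ has mean $n/2$ and variance at most $n\Delta/4$, so by Taylor's formula
$$\EE\Big(1-\frac1n\Big)^{|T|}\le\Big(1-\frac1n\Big)^{n/2}+\frac\Delta{2n}\le\Big(1-\frac1{2n}\Big)^n+\frac\Delta{2n}.$$
Comparing the expectation of \eqref{box1} with \eqref{box2} at $s=\frac12$ yields $2\va\ge\frac1{100\pi\sqrt\Delta}-\frac\Delta{2n}$. This proves the claim.
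\end{proof}

\section{Proof of Lemma \ref{key}}\label{s.tech}

Put $\nu=\mu-\sigma$ and $M=2m$. Let $\mathcal A$ be the compact convex set of positive semidefinite matrices $A$ with $\|A\|\le\sqrt n$. For $A\in\mathcal A$ define
$$B=A-\frac{\tr A}nI,\qquad r_A(z)=z^TBz.$$
We have $\tr B=0$ and $\|B\|\le\sqrt n$. Since $\tr A\le n$, all eigenvalues of $B$ are at least $-1$. By \eqref{mom} and the assumption $\va\ge n^{-m}$,
\begin{equation}\label{r}
r_A\ge-1,\qquad\int r_A\,d\sigma=0,\qquad\int r_A^M\,d\sigma\le Cn^{-m}\le C\va.
\end{equation}

With $\tau$ as in \eqref{psi}, set
$$u(s,t)=\EE f(t+\sqrt s\,\gamma)=\int_0^\infty e^{-s\og^2/2}\cos(\og t)\,d\tau(\og),\qquad\xi(t)=-\partial_su(M+1,t).$$
Then $\xi\in\Psi$, and in particular $\xi$ is bounded and $\xi(0)>0$. The function $u$ and each of its derivatives in $s$ are bounded on $[1,\infty)\times\RR$.

For $0\le l\le M$, the matrix $\Sigma_l=(M+1)I+lB$ is positive definite with trace $(M+1)n$. Moreover, $z^T\Sigma_lz=M+1+lr_A(z)\ge1$ on the sphere. Averaging \eqref{hyp} over the points $x+\Sigma_l^{1/2}g$ and using \eqref{W}, we obtain
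\begin{equation}\label{test}
\Big|\int u\big(M+1+lr_A(z),\,x\cdot z\big)\,d\nu(z)\Big|\le C\va W(x),\qquad l=0,\dots,M.
\end{equation}
Our aim is to differentiate this inequality in $l$ at the cost of a constant factor. The $M$th difference in $l$ is nonnegative at $x=0$, and it will control the error.

\subsection{Concentration with respect to $\mu$}
For a real number $r\ge-1$ let
\begin{align*}
G(r)&=\sum_{l=0}^M(-1)^l\binom Ml\,u(M+1+lr,0)\\
&=\int_0^\infty e^{-(M+1)\og^2/2}\big(1-e^{-r\og^2/2}\big)^M\,d\tau(\og).
\end{align*}
The first expression is an $M$th difference with step $r$, so $G(r)\le Cr^M$. In the second, $M$ is even and $|1-e^{-\lambda r}|\ge(1-e^{-\lambda})\min\{|r|,1\}$ for all $\lambda>0$. Hence $G(r)\ge c\min\{|r|,1\}^M$. Using \eqref{test} with $x=0$, and then \eqref{r}, we find that
\begin{equation}\label{conc}
\int\min\{|r_A|,1\}^M\,d\mu\le C\int G(r_A)\,d\mu\le C\int G(r_A)\,d\sigma+C\va\le C_1\va
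\end{equation}
for all $A\in\mathcal A$.

\subsection{Differentiation}
Choose numbers $c_0,\dots,c_M$ such that $\sum_lc_lP(l)=-P'(0)$ for all polynomials $P$ of degree at most $M$. For $r\ge-1$, write $\bar r=r$ if $r\le1$ and $\bar r=0$ otherwise. Then, uniformly in $t$,
$$\Big|\sum_{l=0}^Mc_l\,u(M+1+lr,t)-\bar r\,\xi(t)\Big|\le C\min\{|r|,1\}^M.$$
For $|r|\le1$ this is Taylor's formula, and for $r>1$ it holds because $u$ is bounded.

We substitute $r=r_A(z)$ and $t=x\cdot z$, and integrate against $\mu$ and $\sigma$. Using \eqref{r}, \eqref{test}, \eqref{conc}, and, in the integral against $\sigma$, the bound $|r-\bar r|\le r^M$, we arrive at
\begin{equation}\label{trunc}
\Big|\int\bar r_A(z)\,\xi(x\cdot z)\,d\mu(z)-\int r_A(z)\,\xi(x\cdot z)\,d\sigma(z)\Big|\le C\va W(x).
\end{equation}
At $x=0$ the second integral vanishes. Since $\xi(0)>0$, this gives
\begin{equation}\label{mean}
\Big|\int\bar r_A\,d\mu\Big|\le C_2\va\quad\text{for all }A\in\mathcal A.
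\end{equation}

\subsection{Removing the truncation}
The points discarded in $\bar r_A$ depend on $A$. We now make a single choice which serves all $A$ at once.

Let $\mathcal M$ be the set of measures $0\le\mu'\le\mu$ of mass at least $1-C_1\va$. It is a compact convex subset of a finite-dimensional space. For each $A\in\mathcal A$, the restriction $\mu_A$ of $\mu$ to $\{r_A\le1\}$ belongs to $\mathcal M$ by \eqref{conc}. It satisfies $\int r_A\,d\mu_A\le C_2\va$ by \eqref{mean}. The map $(A,\mu')\mapsto\int r_A\,d\mu'$ is bilinear, so von Neumann's minimax theorem provides one measure $\mu'\in\mathcal M$ such that
$$\int r_A\,d\mu'\le C_2\va\quad\text{for all }A\in\mathcal A.$$

Since $r_A-\bar r_A\ge0$ and $|\bar r_A|\le1$, it follows from \eqref{mean} that
$$\int|r_A-\bar r_A|\,d\mu'=\int r_A\,d\mu'-\int\bar r_A\,d\mu+\int\bar r_A\,d(\mu-\mu')\le(2C_2+C_1)\va.$$
As $\xi$ is bounded and $W\ge1$, we may therefore replace $\bar r_A\,d\mu$ in \eqref{trunc} first by $\bar r_A\,d\mu'$ and then by $r_A\,d\mu'$. In view of \eqref{H}, the result is
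\begin{equation}\label{dual}
\big|\tr\big(A\,H_{\xi,\mu'}(x)\big)\big|\le C\va W(x)\quad\text{for all }A\in\mathcal A,\ x\in\RR^n.
\end{equation}

Finally, fix $x$ and let $H_+$ and $H_-$ be the positive and negative parts of $H_{\xi,\mu'}(x)$. If $H_\pm\ne0$, then $A=\sqrt n\,H_\pm/\|H_\pm\|$ belongs to $\mathcal A$, and \eqref{dual} gives $\sqrt n\,\|H_\pm\|\le C\va W(x)$. Adding the two bounds proves the lemma. \qed

\end{document}
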